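\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Sharp spectral transition for singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jitomirskaya and Yang excluded eigenvalues of quasiperiodic Schr\"odinger operators with meromorphic potentials on $\{E:L(E)<\delta(\alpha,\theta)\}$, and conjectured that monotonicity makes this threshold sharp. We prove this for every meromorphic potential monotone on a period, and for a wider Lipschitz class, at all irrational frequencies and all phases. The spectrum is pure point on $\{L(E)>\delta\}$, and the eigenfunctions decay at the exact rate $L(E)-\delta$. For meromorphic potentials with a simple pole and positive derivative, we give a criterion for eigenvalues that also covers the line $L(E)=\delta$.
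\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the operators
\begin{equation}\label{H}
(H_{\alpha,\theta}u)_m=u_{m+1}+u_{m-1}+V(\theta+m\alpha)u_m,\qquad V=g/f,
\end{equation}
on $\ell^2(\Z)$, with $\alpha$ irrational. The real functions $f,g$ are Lipschitz, either both $1$-periodic or both $1$-antiperiodic, and $\ln|f|\in L^1(0,1)$. We rescale them so that $\int_0^1\ln|f|=0$. The phase $\theta$ is any number with $f(\theta+m\alpha)\ne0$ for all $m$.

Write $L(E)$ for the Lyapunov exponent, $p_n/q_n$ for the convergents of $\alpha$, and $\|x\|=\dist(x,\Z)$ for real $x$. Put
\begin{equation}\label{delta}
\delta=\delta(\alpha,\theta)=\max\Big\{0,\ \limsup_{n\to\infty}\frac{\ln q_{n+1}+\sum_{j=0}^{q_n-1}\ln|f(\theta+j\alpha)|}{q_n}\Big\}.
\end{equation}
If $f$ is analytic, with zeros $\theta_l\in[0,1)$ listed with multiplicity, then by Lemma \ref{index} this is the positive part of the index of Jitomirskaya and Yang \cite{JY},
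\begin{equation}\label{JYindex}
\limsup_{n\to\infty}\frac{\ln q_{n+1}+\sum_l\ln\|q_n(\theta-\theta_l)\|}{q_n}.
\end{equation}

We call $V$ \emph{monotone} if $f$ vanishes exactly on $\Z$, $g(0)\neq0$, $V$ is nondecreasing on $(0,1)$, and $V'\ge\gamma_0>0$ a.e.\ on some open interval $J_0\subset(0,1)$. The last condition is automatic when $V\in C^1(0,1)$. Up to translation and reflection, the class therefore contains every meromorphic potential that is monotone on a period. Poles of higher order, critical points and flat pieces are allowed.

\begin{thm}\label{main}
The following hold for all $\alpha$ and $\theta$.
\begin{enumerate}
\item No $E$ with $L(E)<\delta$ is an eigenvalue of $H_{\alpha,\theta}$.
\item If $V$ is monotone, the spectrum is purely singular continuous on $\{L(E)<\delta\}$ and pure point on $\{L(E)>\delta\}$. For $E$ in the second set, every nontrivial polynomially bounded solution of $H_{\alpha,\theta}u=Eu$ satisfies
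\begin{equation}\label{rate}
\limsup_{|m|\to\infty}\frac{\ln(|u_m|+|u_{m-1}|)}{|m|}=-(L(E)-\delta).
\end{equation}
\end{enumerate}
\end{thm}

Our second result includes the transition line.

\begin{thm}\label{line}
Let $V$ be monotone, with $f,g$ real analytic, a simple pole, and $V'>0$ on $(0,1)$. Then $L$ is positive and real analytic, and $\{E:L(E)=\delta\}$ is finite. A real number $E$ is an eigenvalue of $H_{\alpha,\theta}$ if and only if $H_{\alpha,\theta}u=Eu$ has a nontrivial bounded solution and
\[
\sum_n\Delta_n^2<\infty,\qquad \Delta_n=\frac{q_{n+1}}{q_n}\,\|q_n\theta\|\,e^{-q_nL(E)}.
\]
\end{thm}

Let $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$. Then $\delta\le\beta$ by Lemma \ref{upper}, and $\delta=\beta$ for a.e.\ $\theta$ by the ergodic theorem.

\smallskip
\noindent{\bf Remark.} Monotonicity between consecutive poles does not suffice in part (2). For $V=\tan2\pi x$, operator \eqref{H} is the Maryland model with parameters $(2\alpha,2\theta)$. Suppose $\beta(\alpha)$ is large, finite, and attained along even $q_n$, so that $\beta(2\alpha)\ge2\beta(\alpha)$. By Theorem \ref{mar} below, for a.e.\ $\theta$ the spectrum is singular continuous on the nonempty open set $\{\delta<L(E)<2\delta\}$.

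\smallskip
For analytic $f$, part (1) of Theorem \ref{main} is the main result of \cite{JY}. It builds on the sharp form \cite{AYZ} of Gordon's argument \cite{Go}; a version for H\"older $f,g$ is in \cite{YZ}. Jitomirskaya and Yang pointed out that the threshold is not sharp in general, and conjectured that monotonicity may force point spectrum on the other side of it. Part (2) proves this conjecture for potentials monotone on a period. It was known for the exactly solvable Maryland model $V=\lambda\tan\pi x$.

\begin{thm}[\cite{JL,HJY}]\label{mar}
The Maryland model has spectrum $\R$, which is singular continuous on $\{L(E)<\delta\}$ and pure point on $\{L(E)>\delta\}$. In the second set, eigenfunctions decay at rate at least $L(E)-\delta$.
\end{thm}

The proof in \cite{JL} uses a Cayley transform. The proof in \cite{HJY} interprets close approaches to the pole as anti-resonances, and relies on the determinants being polynomials in $\tan\pi\theta$. Energies with $L(E)=\delta$ are left undecided in \cite{HJY}. For the almost Mathieu operator the critical line is studied in \cite{AJZ}.

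Localization for general monotone potentials was proved for Diophantine $\alpha$ in \cite{JK1,K}. For arbitrary $\alpha$, Jitomirskaya and Kachkovskiy obtained the following.

\begin{thm}[\cite{JK2,JK3}]\label{jk}
Suppose $V(y)-V(x)\ge\gamma(y-x)$ for $0\le x<y<1$, with $\gamma>0$, and $\ln(1+|V|)\in L^1(0,1)$. Then the spectrum is pure point on $\{L(E)>\beta\}$ for all $\theta$, and singular continuous on $\{0<L(E)<\beta\}$ for a.e.\ $\theta$.
\end{thm}

Jitomirskaya, Levi and Stoiber \cite{JLS} extended this to bounded potentials with flat pieces. These results do not reach the region $\delta<L(E)\le\beta$, which can be the whole real line. Theorem \ref{main} settles this region for our class. Unlike Theorem \ref{jk}, it does not cover jumps or singularities weaker than a simple pole. We also give no sharp threshold for general potentials with several poles, and Theorem \ref{line} does not identify the energies that admit bounded solutions.

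Several ingredients come from earlier work. Counting monotone eigenvalue branches goes back to \cite{JK1,K}, and level spacing for rational approximants appears in \cite{JS}. Lemmas \ref{uc} and \ref{mass} adapt the unique continuation and mass transfer ideas of \cite{JLS} to potentials with a pole. The recursion between resonant sites is the scheme of \cite{JL2,HJY}. Here we derive it without Lagrange interpolation, from the monotone rotation of two directions, and this is what produces the gain from $\beta$ to $\delta$. Lemma \ref{trace} uses complexification as in \cite{AK,Av}.

\section{Preliminaries: cocycles and two-sided estimates}
Fix $E\in\R$ and write $L=L(E)$. Let
\[
A(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad D(x)=f(x)A(x),
\]
so that $D$ is Lipschitz. Set $A_k(x)=A(x+(k-1)\alpha)\cdots A(x)$. Define $D_k$ and $F_k$ in the same way from $D$ and $f$. Then
\[
L=\inf_k\frac1k\int_0^1\ln\|A_k\|=\inf_k\frac1k\int_0^1\ln\|D_k\|.
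\]
We abbreviate $A_{[a,b)}=A_{b-a}(\theta+a\alpha)$, and likewise for $D$ and $F$. A hat denotes the adjugate of a $2\times2$ matrix. Thus $\|\widehat B\|=\|B\|$, $B+\widehat B=(\tr B)I$ and $\det(v,\widehat Bw)=\det(Bv,w)$.

Throughout, $n$ is large, $q=q_n$, $\tau=q\alpha-p_n$ and $\eta=|\tau|$. Recall that
\[
\frac1{2q_{n+1}}\le\eta\le\frac1{q_{n+1}},\qquad \|j\alpha\|\ge\frac1{2q}\quad(0<|j|<q).
\]
Terms $o(q)$ and constants $c,C>0$ may depend on $f,g,\alpha,\theta,E$ and the solution under study. They are uniform in sites, intervals and variable phases.

\begin{lemma}\label{upper}
For $0\le k\le q$ and $x,x'\in\R$,
\[
\|D_k(x)\|\le e^{kL+o(q)},\qquad \|D_k(x)-D_k(x')\|\le|x-x'|e^{kL+o(q)}.
\]
The same holds for $F_k$ with $0$ in place of $L$.
\end{lemma}
\begin{proof}
A continuous cocycle $B$ over an irrational rotation, with finite exponent $L(B)$, satisfies $\|B_k(x)\|\le C_\varepsilon e^{k(L(B)+\varepsilon)}$ for every $\varepsilon>0$; see \cite{Fu} or \cite[Lemma 2.2]{JY}. Apply this to the $2$-periodic functions $D$ and $f$, and telescope the differences.
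\end{proof}

\begin{lemma}\label{index}
We have
\begin{equation}\label{sine}
\prod_{j=0}^{q-1}|2\sin\pi(x+j\alpha)|=2|\sin\pi qx|+O(\eta e^{o(q)}).
\end{equation}
For analytic $f$, $\delta$ is the positive part of \eqref{JYindex}.
\end{lemma}
\begin{proof}
Replacing $\alpha$ by $p_n/q$ turns the product into $2|\sin\pi qx|$ and moves each factor by at most $2\pi\eta$. The error is at most $2\pi q\eta\max_i\prod_{j\ne i}(|2\sin\pi(x+j\alpha)|+2\pi\eta)$. This is at most $\eta e^{o(q)}$, by unique ergodicity applied to $\ln(|2\sin\pi x|+\varepsilon)$. An analytic $f$ equals $\prod_l2\sin\pi(x-\theta_l)$ times a nonvanishing function, which contributes $e^{o(q)}$ to $|F_q|$. The second claim follows.
\end{proof}

From now on $u$ is a real solution of $H_{\alpha,\theta}u=Eu$, and $U(m)=(u_m,u_{m-1})^T$ with $\|U(0)\|=1$. We use the following form of the Poisson formula.

\begin{lemma}\label{poisson}
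For $a\le m\le b$ and $e,e'\in\R^2$,
\begin{multline}\label{ident}
\det(D_{[a,b)}e,e')\,U(m)=\det(e,U(a))\,F_{[a,m)}\widehat D_{[m,b)}e'\\+\det(U(b),e')\,F_{[m,b)}D_{[a,m)}e.
\end{multline}
If $b-a\le q$ and $\|D_{[a,b)}\|\ge e^{(b-a)L-\omega}$, then
\[
\|U(m)\|\le e^{\omega+o(q)}\Big(|F_{[a,m)}|e^{-L(m-a)}\|U(a)\|+|F_{[m,b)}|e^{-L(b-m)}\|U(b)\|\Big).
\]
\end{lemma}
\begin{proof}
Any three vectors in $\R^2$ satisfy
\begin{equation}\label{cramer}
\det(\xi,\zeta)U=\det(\xi,U)\zeta+\det(U,\zeta)\xi.
\end{equation}
Take $U=U(m)$, $\xi=A_{[a,m)}e$, $\zeta=A_{[m,b)}^{-1}e'$, and multiply by $F_{[a,b)}$ to get \eqref{ident}. Then choose unit vectors with $|\det(D_{[a,b)}e,e')|=\|D_{[a,b)}\|$ and use Lemma \ref{upper}.
\end{proof}

The factors $|F|$ in this bound are at most $e^{o(q)}$, and we usually drop them. Finally, put
\[
M(t)=D_q(\theta+t),\quad \Phi(t)=F_q(\theta+t),\quad T(t)=\tr M(t),\quad U_k=U(kq),\quad r_k=\|U_k\|.
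\]
Since $A_{[kq,(k+1)q)}=A_q(\theta+k\tau)$,
\begin{equation}\label{step}
M(k\tau)U_k=\Phi(k\tau)U_{k+1},\qquad \widehat M((k-1)\tau)U_k=\Phi((k-1)\tau)U_{k-1}.
\end{equation}

\section{Absence of point spectrum}
The argument of \cite{AYZ,JY} has a quantitative form.

\begin{lemma}\label{gordon}
Suppose $0<\delta'<\delta$ and $u_m\to0$ as $|m|\to\infty$. Then $r_1\ge e^{-(L-\delta')q-o(q)}$ for infinitely many $n$.
\end{lemma}
\begin{proof}
Take $n$ with $|\Phi(0)|\ge\eta e^{\delta'q}$. By Lemma \ref{upper}, $|\Phi(\pm\tau)|\le2|\Phi(0)|$. Adding the identities \eqref{step} gives, for $k=0,1$,
\[
\big\|T(0)U_k-\Phi(k\tau)U_{k+1}-\Phi((k-1)\tau)U_{k-1}\big\|\le\varepsilon_n|\Phi(0)|r_k,\qquad \varepsilon_n=e^{(L-\delta')q+o(q)}.
\]
The case $k=0$ yields $|T(0)/\Phi(0)|\le r_1+2r_{-1}+\varepsilon_n$. The case $k=1$ then yields
\[
1\le(r_1+2r_{-1}+2\varepsilon_n)r_1+2r_2.
\]
As $r_{\pm1},r_2\to0$, eventually $\varepsilon_nr_1\ge1/3$.
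\end{proof}

If $L<\delta$, choose $\delta'\in(L,\delta)$. The lemma then contradicts $r_1\to0$. This proves Theorem \ref{main}(1).

\section{Localization}
In the rest of the paper $V$ is monotone, $L>0$, and $u$ is polynomially bounded. Call a site $m$ \emph{$\rho$-regular} if
\[
\|U(m)\|\le\tfrac12e^{-\rho|m-m'|}\|U(m')\|\quad\text{for some }m'\in\Z.
\]
The following lemma is proved in Section \ref{sec:reg}.

\begin{lemma}\label{reg}
Fix $0<\rho<\rho'\le L$ and $0<\kappa<1/5$. For large $n$, a site $m$ is $\rho$-regular whenever
\begin{equation}\label{hyp}
\kappa q\le|m|\le\frac{q_{n+1}}{10}\qquad\text{and}\qquad|\Phi(0)|\le\Big(1+\frac{|m|}q\Big)\eta\,e^{(L-\rho')q}.
\end{equation}
\end{lemma}

Regularity gives decay by a maximum principle. Suppose $1\le m_1\le m_0$ and all sites of $[m_1,2m_0]$ are $\rho$-regular. The function $e^{-\rho|m-m_0|}\|U(m)\|$ attains a positive maximum on $\Z$, and it cannot do so at a regular site. Therefore
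\begin{equation}\label{max}
\|U(m_0)\|\le Cm_0^C\,e^{-\rho(m_0-m_1)}.
\end{equation}
The same holds on the negative half-line.

\subsection{Proof of Theorem \ref{main}(2)}
A potential unbounded on both half-lines has no absolutely continuous spectrum \cite{SS}. So part (1) gives the statement on $\{L<\delta\}$.

Let $L>\delta$ and $0<\rho<\rho'<L-\delta$. By \eqref{delta}, the second condition in \eqref{hyp} holds for all $m$ once $n$ is large. Given large $|m|$, choose $n$ with $q_n/20\le|m|<q_{n+1}/20$. Lemma \ref{reg} and \eqref{max} give
\[
\|U(m)\|\le C|m|^Ce^{-\rho(1-20\kappa)|m|}.
\]
Letting $\kappa\to0$ and $\rho\to L-\delta$ proves ``$\le$'' in \eqref{rate}. Spectral measures are carried by the energies that admit polynomially bounded solutions \cite{Be}. Hence the spectrum on $\{L>\delta\}$ is pure point.

If $\delta>0$, the inequality ``$\ge$'' is Lemma \ref{gordon}. Let $\delta=0$ and $l=\lfloor q/2\rfloor$. The points $\theta+j\alpha$, $-l\le j<l$, are $\frac1{2q}$-separated modulo $1$. So for $I=[0,l)$ or $I=[-l,0)$, all those with $j\in I$ lie at distance at least $\frac1{4q}$ from $\Z$. Near the pole, $-\ln|f|=\ln|V|+O(1)$, and $\ln|V|$ is monotone on either side. The points within $\varepsilon$ of $\Z$ thus contribute at most $Cq\int_{-\varepsilon}^\varepsilon\ln|V|$ to $-\ln|F_I|$. By equidistribution, the others contribute $-l\int_\varepsilon^{1-\varepsilon}\ln|f|+o(q)$. Letting $\varepsilon\to0$ gives $|F_I|\ge e^{-o(q)}$, hence $\|A_I\|\le e^{lL+o(q)}$. Therefore $\max_\pm\|U(\pm l)\|\ge e^{-lL-o(q)}$. \qed

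\section{Key lemmas}
Fix an open interval $J$ whose closure lies in $J_0$. Membership in $J$ is understood modulo $1$.

\begin{lemma}\label{uc}
Suppose $x+j\alpha\notin\Z$ for $j\ge0$, and $w$ is a nontrivial real solution of
\[
w_{j+1}+w_{j-1}+V(x+j\alpha)w_j=\lambda w_j,\qquad j\ge0.
\]
Then $w_j\ne0$ for some $j\ge0$ with $x+j\alpha\in J$. The same is true on the half-line $j\le0$.
\end{lemma}
\begin{proof}
Suppose not. Let $J'$ be the middle third of $J$, and take $r>1$ with $\|r\alpha\|<|J'|$. For $y\in J'$, let $v^y$ be the solution at phase $y$ with $v^y_0=0$, $v^y_1=1$. It is defined up to index $r$ for $y$ outside a finite set $Z$.

If $y=x+i\alpha\in J'$ with $i\ge0$, then $w_{i+\cdot}$ is a nonzero multiple of $v^y$, so $v^y_r=0$. By density, $v^y_r=0$ on $J'\setminus Z$. Thus $v^y$ is a Dirichlet eigenvector on $[1,r-1]$ whose eigenvalue does not depend on $y$. Differentiating gives $\sum_{0<j<r}V'(y+j\alpha)(v_j^y)^2=0$ a.e., and every term must vanish. Hence $\partial_yv^y$ solves the homogeneous equation with zero initial data. So $(v^y_j)_{j\le r}$ is constant on each component of $J'\setminus Z$.

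At a point of $Z$ exactly one value $V(y+j\alpha)$ blows up, which forces $v_j^y=0$ on both sides. That value then does not enter the recursion, so the constants on the two sides agree.

Since $r$ can be arbitrarily large, all $w_{i+\cdot}$ with $x+i\alpha\in J'$ are nonzero multiples of one sequence $v$. If $l>0$ and $\|l\alpha\|<|J'|$, two such $i$ differ by $l$. So the zero set of $v$, which contains $0$, is invariant under adding $l$. Taking the coprime values $l=q_n,q_{n+1}$, we find that $v$ vanishes at all large integers, a contradiction. For $j\le0$, replace $\alpha$ by $-\alpha$.
\end{proof}

Let $K(x)$ be the Schr\"odinger matrix on the cycle $\Z/q\Z$ with potential $V(x+j\alpha)$, $0\le j<q$.

\begin{lemma}\label{mass}
For large $n$, and whenever $K(x)$ is defined, each unit eigenvector $\psi$ of $K(x)$ with eigenvalue in $[E-3,E+3]$ satisfies $\sum_{j:\,x+j\alpha\in J}\psi_j^2\ge c$.
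\end{lemma}
\begin{proof}
Otherwise, along a subsequence of $n$, there are such real $\psi$ for which the sum is less than some $\varepsilon_n\to0$. Extend $\psi_j$ and $y_j=x+j\alpha$ periodically from $[0,q)$. Then $\|y_{j+1}-y_j-\alpha\|\le\eta$ for all $j$. Put $\omega_j=1+\varepsilon_n^{-1}\mathbf 1_J(y_j)$. Summing over $i\in\Z/q\Z$ shows that some $i$ satisfies
\[
\psi_i\ne0,\qquad\sum_{j\in\Z}2^{-|j|}\omega_{i+j}\psi_{i+j}^2\le6\psi_i^2.
\]
Along a further subsequence, $\psi_{i+j}/\psi_i\to w_j$, $y_i\to x_*$ modulo $1$, and the eigenvalues converge. The limit has $w_0=1$ and vanishes wherever $x_*+j\alpha\in J$. It solves the eigenvalue equation at phase $x_*$, except at a site with $x_*+j\alpha\in\Z$, where it vanishes. There is at most one such site, and it is not $0$. This contradicts Lemma \ref{uc} on one of the half-lines.
\end{proof}

\begin{lemma}\label{repel}
There is $\gamma>0$ such that, for large $n$ and $x,x'\notin\alpha\Z+\Z$:
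\begin{enumerate}
\item the eigenvalues of $K(x)$ in $[E-1,E+1]$ are simple and $\frac\gamma{2q}$-separated;
\item if $|x-x'|\le\frac1{4q}$, then any eigenvalue of $K(x)$ and any eigenvalue of $K(x')$ that lie in $[E-1,E+1]$ differ by at least $\gamma|x-x'|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $y\in(\R\setminus\Z)^q$, consider the cyclic matrix with potential $V(y_j)$, and set
\[
\N(y,\mu)=\sum_j\lfloor y_j\rfloor+\#\{\text{eigenvalues}>\mu\}.
\]
This is nondecreasing in each $y_j$. Between integers, this follows from min-max. Across integers, the first term gains at least $1$, while a rank one perturbation lowers the second by at most $1$. We write $\N(x,\mu)$ when $y_j=x+j\alpha$.

For small $t>0$, $K(x+t)-K(x)$ dominates $\gamma_0t$ times the projection onto the sites with $x+j\alpha\in J$. By Lemma \ref{mass} and first order perturbation theory, each ordered eigenvalue in $[E-3,E+3]$ has lower right derivative at least $c\gamma_0$. Fix $0<\gamma<\min(1,c\gamma_0)$. Then
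\begin{equation}\label{speed}
\N(x+t,\mu+\gamma t)\ge\N(x,\mu)\qquad(|\mu-E|\le2,\ 0\le t\le1/q).
\end{equation}
Indeed, between the finitely many poles we may raise $\mu$ at speed $c\gamma_0$. On arbitrarily short intervals around them we keep $\mu$ fixed and use the monotonicity of $\N$.

Next let $\tau'=q_{n-1}\alpha-p_{n-1}$ and $h=|\tau'|\in[\frac1{2q},\frac1q]$. The vector $(x+\tau'+j\alpha)_j$ is obtained from $(x+j\alpha)_j$ in three steps: a cyclic shift by $q_{n-1}$; the addition of an integer vector with sum $q_{n-1}p_n-p_{n-1}q=\operatorname{sgn}\tau'$; and the addition of $\tau$ to $q_{n-1}$ coordinates. The signs of $\tau$ and $\tau'$ are opposite. So $\N(x+\tau',\mu)\le\N(x,\mu)+1$ if $\tau'>0$, and $\N(x+\tau',\mu)\ge\N(x,\mu)-1$ if $\tau'<0$. In both cases
\begin{equation}\label{period}
\N(x+h,\mu)\le\N(x,\mu)+1.
\end{equation}

By \eqref{speed} and \eqref{period}, $\N(x,\mu-\gamma h)\le\N(x,\mu)+1$, which proves (1). For (2), assume $t=x'-x\in(0,h/2]$, and let $\lambda\in\spec K(x)\cap[E-1,E+1]$. For $\mu$ slightly below $\lambda$,
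\[
\N(x',\mu+\gamma t)\ge\N(x,\mu)\ge\N(x,\lambda)+1\ge\N(x+h,\lambda)\ge\N(x',\lambda-\gamma(h-t)).
\]
So $K(x')$ has no eigenvalue in $(\lambda-\gamma(h-t),\lambda+\gamma t)$.
\end{proof}

Let $P(z)=\det(z-K(x))$, so that $P(E)=\tr A_q(x)-2$. Put $d(x)=\min\{1,\dist(E,\spec K(x))\}$.

\begin{lemma}\label{det}
Uniformly in $x\notin\alpha\Z+\Z$,
\begin{equation}\label{det1}
|F_q(x)P(E)|\ge d(x)e^{qL-o(q)},\qquad|F_q(x)|\big(|P(E)|+|P'(E)|\big)\ge e^{qL-o(q)}.
\end{equation}
In particular, if $d(x)\ge e^{-qL/2}$, then $\|D_q(x)\|\ge d(x)e^{qL-o(q)}$.
\end{lemma}
\begin{proof}
Fix $z=E+is$ with $0<s<1$. For a real symmetric matrix $B$ we have $\|(z-B)^{-1}\|\le1/s$. Hence adding or deleting one bond changes $|\det(z-B)|$ by a factor of at most $(1+1/s)^2$. Deleting a row and the corresponding column multiplies it by at most $1/s$.

Let $B_k(x)$ be the Dirichlet matrix on $[0,k)$ at phase $x$, and $\ell_k(x)=\ln|F_k(x)\det(z-B_k(x))|$. The argument of the logarithm extends continuously through the poles. Deleting all bonds bounds it below by $(1+1/s)^{-2k}\prod_j|(zf-g)(x+j\alpha)|$, which is bounded away from zero. So $\ell_k$ is continuous.

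The entries of $A_k(x)$ are $\pm\det(E-B)$, where $B$ is $B_k(x)$ with up to two end sites deleted. Also $|\det(E-B)|\le|\det(z-B)|$. Therefore $\int_0^1\ell_k\ge kL-\ln(2/s^2)$. Cutting the cycle into blocks of length $k$ and fewer than $k$ single sites gives
\[
\ln|F_q(x)P(z)|\ge\sum_{0\le j<\lfloor q/k\rfloor}\ell_k(x+jk\alpha)-\frac{2q}k\ln(1+1/s)-C(s,k).
\]
Use unique ergodicity of the rotation by $k\alpha$, and then let $k\to\infty$. For each fixed $s$ we obtain $|F_q(x)P(z)|\ge e^{qL-o(q)}$.

Let $\lambda_*$ be an eigenvalue nearest to $E$. Among the other eigenvalues in $[E-1,E+1]$, the $l$-th on either side of $E$ is at distance at least $l\gamma/(4q)$ from $E$, by Lemma \ref{repel}(1). Since $\sum_{l\ge1}\ln(1+a^2/l^2)\le\pi a$,
\[
\sum_{\lambda\ne\lambda_*}\ln\frac{|z-\lambda|}{|E-\lambda|}\le\frac{4\pi qs}\gamma+\frac{qs^2}2 .
\]
Letting $s\to0$ gives
\[
|F_q(x)|(1+|E-\lambda_*|)\prod_{\lambda\ne\lambda_*}|E-\lambda|\ge e^{qL-o(q)}.
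\]
This proves the first bound in \eqref{det1}, and the second when $d(x)\ge q^{-3}$. When $d(x)<q^{-3}$, we have $P'(E)=(1+O(1/q))\prod_{\lambda\ne\lambda_*}(E-\lambda)$, and the second bound follows again. Finally, $2\|D_q\|\ge|F_qP(E)|-2|F_q|$.
\end{proof}

The next lemma shows that $E$ is resonant for every window around the origin, and that the resonance is located at the origin.

\begin{lemma}\label{anchor}
Let $a\le-q/5$ and $b=a+q\ge q/5$. Then, for large $n$,
\begin{equation}\label{anch}
d(\theta+a\alpha)\le e^{-qL/6},\qquad\|D_{[a,0)}D_{[0,b)}\|\ge e^{qL-o(q)}.
\end{equation}
If moreover $\eta\le e^{-cq}$ for a fixed $c>0$, then $\|M(0)\|\ge e^{qL-o(q)}$.
\end{lemma}
\begin{proof}
Note that $\|U(m)\|\le e^{o(q)}$ for $|m|\le q$. If the first bound failed, Lemmas \ref{det} and \ref{poisson} would give $1=\|U(0)\|\le e^{qL/6-qL/5+o(q)}$, which is false.

For $x=\theta+a\alpha$, the product rule gives $P'(E)=\sum_{a\le j<b}(A_{[a,j)}A_{[j+1,b)})_{11}$. The $j$-th term equals $-(A_{[a,j)}A_{[j,b)})_{12}$. Also $|P(E)|\le4\|A_{[a,b)}\|$. So \eqref{det1} provides $j\in[a,b)$ with
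\[
\|D_{[a,j)}D_{[j,b)}\|\ge e^{qL-o(q)}.
\]
By Lemma \ref{upper}, Lemma \ref{poisson} applies with $\omega=o(q)$ to both $[a,j)$ and $[j,b)$. If $j\ge0$, the interval $[a,j)$ gives
\[
1\le e^{o(q)}\big(e^{-qL/5}+|F_{[0,j)}|e^{-Lj}\big).
\]
Hence $\|A_{[0,j)}\|\le e^{jL+o(q)}/|F_{[0,j)}|\le e^{o(q)}$. If $j<0$, the interval $[j,b)$ gives $\|A_{[j,0)}\|\le e^{o(q)}$ in the same way. This matrix, of determinant $1$, conjugates $D_{[a,0)}D_{[0,b)}$ and $D_{[a,j)}D_{[j,b)}$ to each other. This proves \eqref{anch}.

Finally, $M(0)=\pm D_{|a|}(\theta+a\alpha+\tau)D_{[0,b)}$. It differs from $\pm D_{[a,0)}D_{[0,b)}$ by at most $\eta e^{qL+o(q)}$.
\end{proof}

\section{Proof of Lemma \ref{reg}}\label{sec:reg}
We take $m>0$; the argument for $m<0$ is its mirror image. Let $\sigma=(L-\rho)/10$. Choose $a\in(-q,0)$ at distance at least $q/5$ from both $0$ and $m$ modulo $q$, and put $b=a+q$. Then $m\in[a+kq,b+kq)$ for some $k\ge0$, at distance at least $q/5$ from both ends. If $k\ge1$, then $m\ge kq-3q/5\ge2kq/5$, and so $k\eta\le\frac1{4q}$.

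\smallskip
\emph{Case 1: $k=0$.} By \eqref{anch} and Lemma \ref{upper}, $\|D_{[0,b)}\|\ge e^{bL-o(q)}$. The site $m$ is at distance at least $\kappa q$ from $0$ and $b$. So it is $\rho$-regular by Lemma \ref{poisson}.

\smallskip
\emph{Case 2: $k\eta\ge e^{-\sigma q}$.} Since $\sigma<L/6$, \eqref{anch} and Lemma \ref{repel}(2) give $d(\theta+a\alpha+k\tau)\ge\frac\gamma2e^{-\sigma q}$. By Lemma \ref{det}, Lemma \ref{poisson} applies to $[a+kq,b+kq)$ with $\omega=\sigma q+o(q)$. As $\sigma<(L-\rho)/5$, the site $m$ is $\rho$-regular.

\smallskip
\emph{Case 3: $k\ge1$ and $k\eta<e^{-\sigma q}$.} By Lemmas \ref{anchor} and \ref{upper},
\begin{equation}\label{full}
\|M(0)\|=e^{qL+o(q)},\qquad\|M(t)-M(0)\|=o(\|M(0)\|)\quad\text{for }|t|\le3e^{-\sigma q}.
\end{equation}
Choose unit vectors with $\|M(0)e\|=\|\widehat M(0)e'\|=\|M(0)\|$. For $|t|\le2e^{-\sigma q}$, put
\[
\xi(t)=M(t-\tau)e,\qquad\zeta(t)=\widehat M(t)e',\qquad\chi(t)=\arg\xi(t)-\arg\zeta(t).
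\]
Both vectors have norm $e^{qL+o(q)}$, and $\chi$ is Lipschitz with oscillation $o(1)$. We claim that
\begin{equation}\label{twist}
\chi'(t)\ge c\quad\text{a.e.}
\end{equation}

Let $v=v(t)$ be a family of solutions at phase $\theta+t$, and $W_j=v_j\partial_tv_{j-1}-v_{j-1}\partial_tv_j$. Away from finitely many poles, and for a.e.\ $t$,
\[
W_{j+1}-W_j=V'(\theta+t+j\alpha)v_j^2,\qquad\partial_t\arg(v_0,v_{-1})=\frac{W_0}{v_0^2+v_{-1}^2}.
\]
The vector $\xi$ is parallel to $(v_0,v_{-1})$ for the solution with fixed data $e$ at site $-q$. There $W_{-q}=0$, so $(\arg\xi)'\ge0$. For $\zeta$ the data $e'$ are fixed at site $q$, so
\[
-(\arg\zeta)'=\frac1{v_0^2+v_{-1}^2}\sum_{0\le j<q}V'(\theta+t+j\alpha)v_j^2.
\]
By Lemma \ref{uc} and compactness of the unit circle, there is $R$ such that every solution at phase $\theta$ satisfies
\[
\sum_{0\le j\le R,\ \theta+j\alpha\in J}v_j^2\ge c(v_0^2+v_{-1}^2).
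\]
For small $|t|$, this inequality persists at phase $\theta+t$ with $c/2$, and the points $\theta+t+j\alpha$ involved stay in $J_0$. This proves \eqref{twist}.

Now apply \eqref{cramer} to $U_l$, $\xi(l\tau)$ and $\zeta(l\tau)$, where $0\le l\le k+1$. By \eqref{step}, $|\det(U_l,\zeta)|\le|\Phi(l\tau)|r_{l+1}$ and $|\det(\xi,U_l)|\le|\Phi((l-1)\tau)|r_{l-1}$. Hence
\begin{equation}\label{three}
|\sin\chi(l\tau)|\,r_l\le e^{-qL+o(q)}\big(|\Phi(l\tau)|r_{l+1}+|\Phi((l-1)\tau)|r_{l-1}\big).
\end{equation}

Let $l_0=\lfloor m/q\rfloor\le k$, and take $l\in\{l_0,l_0+1\}$ with $l\ge1$. Then $1+m/q\le3l$. So \eqref{hyp} and Lemma \ref{upper} give
\[
|\Phi(t)|\le l\eta\,e^{(L-\rho')q+o(q)}\qquad\text{for }|t|\le l\eta.
\]
Use \eqref{three} first at index $0$, where $r_0=1$ and $r_{\pm1}\le e^{o(q)}$. It shows that $|\sin\chi(0)|\le l\eta\,e^{-\rho'q+o(q)}$. By \eqref{twist} and the bound on the oscillation of $\chi$, we get $|\sin\chi(l\tau)|\ge cl\eta/2$. Now \eqref{three} at index $l$ gives
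\begin{equation}\label{rec}
r_l\le e^{-\rho'q+o(q)}\max(r_{l-1},r_{l+1}).
\end{equation}

By \eqref{full} and Lemma \ref{poisson} on $[l_0q,(l_0+1)q)$, we have $\|U(m)\|\le e^{o(q)}e^{-L|m-lq|}r_l$ for some $l\in\{l_0,l_0+1\}$. If $l=0$, then $m$ is $\rho$-regular because $m\ge2q/5$. Otherwise \eqref{rec} gives
\[
\|U(m)\|\le e^{-(\rho'-\rho)q+o(q)}e^{-\rho|m-l'q|}r_{l'}
\]
for $l'=l-1$ or $l'=l+1$, and again $m$ is $\rho$-regular. \qed

\section{The transition line}
Let $V$ be as in Theorem \ref{line}. After dividing $f$ and $g$ by a nonvanishing analytic function, we may take $f=2\sin\pi x$. We write $X\asymp Y$ for $cY\le X\le CY$.

\begin{lemma}\label{trace}
The function $L$ is positive, real analytic, and tends to $\infty$ as $|E|\to\infty$. Along any sequence of $n$ with $\eta\le e^{-qL/2}$ and $T(0)=o(e^{qL})$, we have $|T'(0)|\asymp qe^{qL}$.
\end{lemma}
\begin{proof}
We have $g'f-gf'>0$ on $\R$, and $\im(g\bar f)(x+iy)=y(g'f-gf')(x)+O(y^2)$. So $\im V(x+iy)\ge cy$ for small $y>0$. For $z=x+iy$ and $|\im E|<cy/2$, the continued fraction
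\[
w(z)=E-V(z)-1/w(z-\alpha)
\]
converges, by contraction of the lower half-plane. Its limit is holomorphic in $(z,E)$, with $\im w\le-cy/2$. The vector $v(z)=(w(z-\alpha),1)^T$ satisfies $A(z)v(z)=w(z-\alpha)v(z+\alpha)$. Moreover $|\im w(z)|>|\im w(z-\alpha)|/|w(z-\alpha)|^2$, so $\int_0^1\ln|w(x+iy)|\,dx>0$.

This integral is therefore the Lyapunov exponent of $A(\cdot+iy)$. It is independent of $y$ and harmonic in $E$. The exponent of $D(\cdot+iy)$ exceeds it by $\pi y$, and is convex in $y$, hence continuous at $y=0$. So the integral equals $L(E)$ for real $E$. Since $|w|\ge|E|-C(y)$, the first assertion follows.

Now fix $E$ and a small $y_0<L/(6\pi)$. Let $\im z=y\in\{y_0/2,y_0\}$ and $\Lambda=\prod_{j=-1}^{q-2}w(z+j\alpha)$. The Denjoy--Koksma inequality says that a Birkhoff sum of length $q$ differs from its mean by at most the variation of the function. Hence $|\Lambda|\asymp e^{qL}$ and $|F_q(z)|\asymp e^{\pi qy}$. Also $(A_q(z)-\Lambda)v(z)=O(\eta|\Lambda|)$ and $\|A_q(z)\|\le e^{qL+o(q)}$. So
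\[
\Lambda^2-\Lambda\tr A_q(z)+1=\det(A_q(z)-\Lambda)=O(\eta e^{2qL+o(q)}).
\]
It follows that $|\tr D_q(z)|\asymp e^{qL+\pi qy}$ on both lines.

Expand $\tr D_q(z)=\sum_{l\in q+2\Z}c_le^{i\pi lz}$, where $c_{-l}=\overline{c_l}$. The line $y=y_0$ gives
\[
|c_l|\le Ce^{qL-\pi y_0(|l|-q)}.
\]
By cyclicity of the trace, $\tr D_q(x+\alpha)=(-1)^{p_n}\tr D_q(x)+O(\eta e^{qL+o(q)})$ for real $x$. For $|l|<3q$ and $l\ne\pm q$ we have $|e^{i\pi l\alpha}-(-1)^{p_n}|\ge c/q$, so $|c_l|\le\eta e^{qL+o(q)}$. On the line $y=y_0/2$, the terms with $l\ne-q$ thus sum to $o(e^{qL+\pi qy})$. Hence $|c_{\pm q}|\asymp e^{qL}$. On the real line,
\[
T(t)=2|c_q|\cos(\pi qt+\varphi_n)+O(e^{qL-cq})
\]
for some $\varphi_n$, and this estimate may be differentiated. The second assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{line}}
The claims about $L$ follow from Lemma \ref{trace}. It remains to show that a bounded solution $u$ is in $\ell^2$ exactly when $\sum\Delta_n^2<\infty$. Let $\sigma=L/10$ and $N=2\lceil e^{\sigma q}\rceil$. Call $n$ \emph{critical} if $\Delta_n\ge e^{-\sigma q}$. The other $n$ contribute a finite amount to the series.

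\smallskip
\emph{Step 1: a scalar recursion.} Let $n$ be large and critical. Then $\eta\le\|q\theta\|e^{-(L-\sigma)q}$, so $|\Phi(0)|\asymp\|q\theta\|$ by \eqref{sine}. Write $\varepsilon_n$ for errors of size at most $e^{-(L-2\sigma)q+o(q)}$. For $|k|\le N+1$, Lemma \ref{upper} and \eqref{step} give
\[
\Phi(k\tau)/\Phi(0)=1+\varepsilon_n,\qquad\|M(0)U_k\|\le e^{2\sigma q+o(q)}.
\]
Since $\|M(0)\|\ge e^{qL-o(q)}$ by Lemma \ref{anchor}, all these $U_k$ lie within $\varepsilon_n$ of one line through the origin. Thus
\begin{equation}\label{par}
U_k=s_kU_0+\varepsilon_n,\qquad s_k=\langle U_k,U_0\rangle.
\end{equation}

Let $G_k=\big(M(k\tau)+\widehat M((k-1)\tau)\big)/\Phi(0)$ for $|k|\le N$. By \eqref{step},
\[
G_kU_k=U_{k+1}+U_{k-1}+\varepsilon_n.
\]
The matrix $G_0$ is within $e^{\sigma q+o(q)}$ of $(T(0)/\Phi(0))I$, and $G_0U_0$ is bounded. So $\|G_0\|$ and $|T(0)/\Phi(0)|$ are at most $e^{\sigma q+o(q)}$. In particular, Lemma \ref{trace} applies.

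Telescoping gives $\|M''\|\le e^{qL+o(q)}$, and $M'+\widehat M'=T'I$. By Taylor's formula,
\[
G_k=G_0+k\nu_1I+O(e^{-(L-4\sigma)q+o(q)}),\qquad\nu_1=\frac{\tau T'(0)}{\Phi(0)},\qquad|\nu_1|\asymp\frac1{\Delta_n}.
\]
Put $\nu_0=\langle G_0U_0,U_0\rangle$. Pairing with $U_0$ and using \eqref{par}, we obtain
\begin{equation}\label{stark}
(\nu_0+k\nu_1)s_k=s_{k+1}+s_{k-1}+O(e^{-qL/2}),\qquad|k|\le N.
\end{equation}
As $s_0=1$, the case $k=0$ shows that $\nu_0$ is bounded.

\smallskip
\emph{Step 2: necessity.} If $u\in\ell^2$, then $s_1,s_2\to0$ along critical $n$. By \eqref{stark} with $k=1$, $\nu_1s_1\to1$. So $\Delta_n\le C\|U(q_n)\|$ for large critical $n$, and the series converges.

\smallskip
\emph{Step 3: sufficiency.} Suppose the series converges, so that $\Delta_n\to0$. Let $\mathcal M_n=(\sum_{|m|\le q_n/20}u_m^2)^{1/2}$. It suffices to prove that
\begin{equation}\label{growth}
\mathcal M_{n+1}\le(1+C\Delta_n^2)\mathcal M_n+Ce^{-cq_n}.
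\end{equation}
By \eqref{sine}, $|\Phi(0)|\le\eta(1+\Delta_ne^{qL})e^{o(q)}$. Apply Lemma \ref{reg} with $\rho'=\sigma/2$ and $\kappa=1/40$, and then \eqref{max} with $m_1=m_0/2$. This gives $\|U(m)\|\le e^{-c|m|}$ in two ranges: for $q/20\le|m|\le q_{n+1}/20$ if $n$ is not critical, and for $Nq\le|m|\le q_{n+1}/20$ if it is. The first range proves \eqref{growth} for noncritical $n$.

Let $n$ be critical. By \eqref{stark}, $|s_k|\le C\Delta_n(|s_{k+1}|+|s_{k-1}|+e^{-qL/2})$ for $1\le|k|\le N$. Squaring and summing gives
\begin{equation}\label{sums}
\sum_{|k|\le N}s_k^2\le1+C\Delta_n^2.
\end{equation}
Choose unit vectors with $|\det(M(0)e,e')|=\|M(0)\|$. Apply \eqref{ident} on $[0,q)$ to $u_{kq+\cdot}$, which is a solution at phase $\theta+k\tau$. Divide by $\det(M(k\tau)e,e')$, and replace $k\tau$ by $0$ in the coefficients using Lemma \ref{upper}. For $|k|\le N$ and $0\le j\le q/2$, this yields
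\[
U(kq+j)=\det(e,U_k)Z_j+O(e^{-qL/2+o(q)}),
\]
where $Z_j$ does not depend on $k$ and $\|Z_j\|\le e^{-Lj+o(q)}$. The interval $[-q,0)$ gives the analogous formula for $-q/2\le j\le0$. With \eqref{par} we conclude that, for $|j|\le q/2$,
\[
U(kq+j)=s_kU(j)+O(e^{-qL/2+o(q)}),\qquad\|U(j)\|\le e^{-L|j|+o(q)}.
\]
The errors at these $O(Nq)$ sites have total $\ell^2$ norm $O(e^{-qL/3})$. By \eqref{sums}, the $\ell^2$ norm of $u$ on $|m|\le Nq$ is therefore at most $(1+C\Delta_n^2)\mathcal M_n+Ce^{-cq}$. Together with the decay for $Nq\le|m|\le q_{n+1}/20$, this proves \eqref{growth}. \qed

\end{document}
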